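# Collapsing voids in linear elasticity: identification of the Γ-limit in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Almi, Donnarumma and Friedrich identified the Γ-limit of heterogeneous linearly elastic energies with voids for $d=2$ and $p\ge2$, assuming that two asymptotic cell formulas agree. We prove the identification for all $d\ge2$ and $p>1$, and show that the assumption always holds. Homogenization follows in every dimension, without continuity of the surface density. The main tool is a piecewise Korn inequality in $GSBD^p$, previously known only in the plane. It also removes the planar restriction from the corresponding theorem for Griffith energies.

## 1. Introduction

### 1.1 Setting

Let $d\ge2$ and $1<p<\infty$, and let $\Omega\subset\mathbb R^d$ be a bounded open Lipschitz set. We write $\mathcal H=\mathcal H^{d-1}$, and $e(u)$ for the symmetrized gradient. The parameter $\varepsilon$ runs through a sequence tending to $0$. Consider Borel densities with

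$$
f_\varepsilon(x,0)=0,\qquad \alpha|\mathrm{sym}\,\xi|^p\le f_\varepsilon(x,\xi)\le\beta(1+|\mathrm{sym}\,\xi|^p),\qquad 0<\alpha\le g_\varepsilon(x,\nu)=g_\varepsilon(x,-\nu)\le\beta. \tag{1.1}
$$

For open $A\subset\Omega$ put

$$
G_\varepsilon(E,A)=\int_{A\cap\partial^*E}g_\varepsilon(y,\nu_E)\,d\mathcal H,\qquad
\mathcal E_\varepsilon(u,E,A)=\int_{A\setminus E}f_\varepsilon(y,e(u))\,dy+G_\varepsilon(E,A).
$$

Here $u\in SBV^p(A;\mathbb R^d)$, the void $E$ has finite perimeter in $A$, $u=0$ on $E$, and $J_u\subset\partial^*E$. Otherwise $\mathcal E_\varepsilon=+\infty$.

Given $x$ and a unit vector $\nu$, write $B_\rho=B_\rho(x)$, $H_t^\pm=\{y:\pm(y-x)\cdot\nu>t\}$ and $H^\pm=H_0^\pm$. A *triple* in $B_\rho$ is a partition $(S^+,S^-,E)$ of $B_\rho$ into sets of finite perimeter. Its *contact set* is $B_\rho\cap\partial^*S^+\cap\partial^*S^-$. The cell problems of [ADF] are:

- $m_\varepsilon^{\rm bulk}(\xi,A)$, the infimum of $\int_Af_\varepsilon(y,e(v))\,dy$ over $v\in W^{1,p}$ with $v(y)=\xi y$ near $\partial A$;
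- $m_\varepsilon^{\rm set}(A)$, the infimum of $G_\varepsilon(S,A)$ over sets of finite perimeter with $S=H^-$ near $\partial A$;
- $m_\varepsilon^{\rm jump}(B_\rho)$, the infimum of $G_\varepsilon(E,B_\rho)$ over triples with $\mathcal H$-null contact set and $S^\pm=H^\pm_\varepsilon$ near $\partial B_\rho$.

With $\gamma$ the volume of the unit ball of $\mathbb R^{d-1}$, set

$$
h'(x,\nu)=\limsup_{\rho\to0}\liminf_{\varepsilon\to0}\frac{m_\varepsilon^{\rm jump}(B_\rho)}{\gamma\rho^{d-1}},\qquad
h''(x,\nu)=\limsup_{\rho\to0}\limsup_{\varepsilon\to0}\frac{m_\varepsilon^{\rm jump}(B_\rho)}{\gamma\rho^{d-1}}.
$$

Define $g',g''$ in the same way from $m_\varepsilon^{\rm set}$. Let $\hat f(x,\xi)=\limsup_{\rho\to0}\limsup_{\varepsilon\to0}m^{\rm bulk}_\varepsilon(\xi,B_\rho)/|B_\rho|$.

### 1.2 Previous results

Let $\mathcal G^p(A)$ consist of the pairs $(u,E)$ with $u\in GSBD^p(A)$, $E$ of finite perimeter, and $u=0$ on $E$. We denote by $E^0$ and $E^1$ the points of density $0$ and $1$ of $E$. By [ADF, Theorem 2.1], the following holds along a subsequence.

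**(Γ)** For each open $A\subset\Omega$, the functionals $\mathcal E_\varepsilon(\cdot,\cdot,A)$ Γ-converge, with respect to convergence in measure of $(u,\chi_E)$, to a functional $\mathcal E_0(\cdot,\cdot,A)$. The domain of $\mathcal E_0(\cdot,\cdot,\Omega)$ is $\mathcal G^p(\Omega)$, and there

$$
\mathcal E_0(u,E,A)=\int_Af_0(y,e(u))\,dy+\int_{A\cap\partial^*E}g_0(y,\nu_E)\,d\mathcal H+\int_{A\cap J_u\cap E^0}h_0(y,[u],\nu_u)\,d\mathcal H. \tag{1.2}
$$

The surface densities are

$$
g_0(x,\nu)=\limsup_{\rho\to0}\frac{m_0(0,H^-,B_\rho)}{\gamma\rho^{d-1}},\qquad
h_0(x,\zeta,\nu)=\limsup_{\rho\to0}\frac{m_0(\zeta\chi_{H^+},\emptyset,B_\rho)}{\gamma\rho^{d-1}},
$$

where $m_0(u,E,A)$ is the infimum of $\mathcal E_0(\cdot,\cdot,A)$ over pairs in $\mathcal G^p(A)$ equal to $(u,E)$ near $\partial A$.

The identification theorem [ADF, Theorem 2.4] holds along a further subsequence and *assumes* $h'=h''$. It shows that $f_0$ and $g_0$ can be replaced in (1.2) by $\hat f$ and $g''$. It shows that $h_0$ can be replaced by $h''$ **if $d=2$ and $p\ge2$**. The homogenization theorem [ADF, Theorem 2.6] has the same restriction. It also requires a continuous surface density, except in the periodic case.

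In all dimensions, [ADF] proves $h_0\le h'$ and $2g''\le h'$, and obtains $h'=h''=2g''$ when the $g_\varepsilon$ are continuous. The equality $h'=h''$ in general is left open in [ADF, Remark 2.3].

For $d\ge3$, the density $h_0$ was known for relaxation problems: see [CF] and [ADF, Theorem 2.8]. For energies controlling the full gradient, see [BCS] and Solci's periodic result described in [ADF]. For Griffith energies, the identification for general sequences of surface densities is also restricted to $d=2$, $p\ge2$ [FPS, Theorem 2.4].

The obstruction in both settings is the piecewise Korn inequality of Friedrich [F, Theorem 2.1], refined by Friedrich and Solombrino [FS, Theorem 4.1]. To our knowledge it has been proved only in the plane. In higher dimensions the cases $e(u)=0$ [CGP] and of a small jump set [CCS] are known.

### 1.3 New results

**Theorem A.** *Let $d\ge2$ and $1<p<\infty$, and assume (1.1) and (Γ). Without passing to a further subsequence, the following hold for every $x\in\Omega$, every unit vector $\nu$ and every $\zeta\ne0$.*

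*(a) We have*
$$h_0(x,\zeta,\nu)=h'(x,\nu)=h''(x,\nu)=:\hat h(x,\nu),\qquad g_0(x,\nu)=g'(x,\nu)=g''(x,\nu)=:\hat g(x,\nu).$$

*(b) We have $2\hat g(x,\nu)\le\hat h(x,\nu)\le\hat g(x,\nu)+\beta$.*

*(c) The equality $\hat h(x,\nu)=2\hat g(x,\nu)$ holds if every $g_\varepsilon$ is upper semicontinuous in the space variable. It also holds if $\hat g(\cdot,\nu)$ is upper semicontinuous at $x$.*

Thus, in every dimension, the cost of a collapsed void depends neither on the jump height nor on the bulk densities. Since $h'=h''$ is automatic, the bulk identification of [ADF] applies unconditionally. Along a subsequence, the Γ-limit is therefore (1.2) with densities $\hat f,\hat g,\hat h$. Every value allowed by (b) occurs (Remark 6.3).

Below, $Q_r(y)$ is the cube of side $r$ centred at $y$, and $Q_r^\nu(y)$ is such a cube with two faces orthogonal to $\nu$.

**Corollary B (homogenization).** *Let $d\ge2$ and $1<p<\infty$. Let $f_\varepsilon(x,\xi)=f(x/\varepsilon,\xi)$ and $g_\varepsilon(x,\nu)=g(x/\varepsilon,\nu)$ satisfy (1.1), with $f,g$ Borel. Suppose, as in [ADF, Theorem 2.6], that the limits*

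$$
f_{\rm hom}(\xi)=\lim_{r\to\infty}\frac{m_1^{\rm bulk}(\xi,Q_r(rx))}{r^d},\qquad
g_{\rm hom}(\nu)=\lim_{r\to\infty}\frac{m_1^{\rm set}(Q^\nu_r(rx))}{r^{d-1}}
$$

*exist and are independent of $x\in\mathbb R^d$. In the second, the boundary of the half-space passes through $rx$. Then $\mathcal E_\varepsilon(\cdot,\cdot,\Omega)$ Γ-converges to the functional with domain $\mathcal G^p(\Omega)$ given by*

$$
\int_{\Omega\setminus E}f_{\rm hom}(e(u))\,dy+\int_{\Omega\cap\partial^*E}g_{\rm hom}(\nu_E)\,d\mathcal H+2\int_{J_u\cap E^0}g_{\rm hom}(\nu_u)\,d\mathcal H.
$$

The main work lies in the next theorem. A *rigid motion* is an affine map with skew-symmetric gradient.

**Theorem C (piecewise Korn inequality).** *Let $d\ge2$, $1<p<\infty$ and $0<\theta<1$. There is $C=C(\Omega,p,\theta)$ with the following property. Let $u\in GSBD^p(\Omega)$ and $M=\mathcal H(J_u)+\mathcal H(\partial\Omega)$. Then there are a Caccioppoli partition $(P_j)$ of $\Omega$ and rigid motions $a_j$ such that $v=u-\sum_ja_j\chi_{P_j}$ lies in $BV\cap L^\infty$ and*

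$$
\sum_j\mathcal H(\Omega\cap\partial^*P_j\setminus J_u)\le\theta M,\qquad
\|v\|_{L^\infty}\le \frac CM\|e(u)\|_{L^p},\qquad |Dv|(\Omega)\le C\|e(u)\|_{L^p}.
$$

In the plane, [F] also bounds $\nabla v$ in $L^q$ for subcritical $q>1$. We neither prove nor need such a bound. Section 7 applies Theorem C to Griffith energies.

**Method.** A nonzero skew matrix has rank at least two. This yields a Hardy inequality, by which logarithmic level sets of piecewise rigid maps create little new boundary (Section 3). We use it to show that any piecewise rigid approximation can be replaced by one whose interfaces lie almost entirely in $J_u$, at the price of a constant factor in the error (Section 4). Theorem C then follows by induction on scales (Section 5).

The refinement step plays the role of the planar refinement in [FS]. The growth argument in Lemma 4.3 is modelled on region growing in graph partitioning [LR].

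## 2. Preliminaries

We use standard facts on sets of finite perimeter from [AFP]. We write $\operatorname{Per}$ for perimeter in $\mathbb R^d$ and $\ell(Q)$ for the side of a cube. Relations between sets hold up to Lebesgue null sets, and relations between surfaces up to $\mathcal H$-null sets.

A *partition* of a bounded set $D$ always means an at most countable partition $(P_j)$ with $\sum_j\operatorname{Per}(P_j)<\infty$. Put $\Sigma=\bigcup_j\partial^*P_j$. By [AFP, Theorem 4.17], $\mathcal H$-a.e. point of $D^1$ either lies in one $P_j^1$, or lies in the boundaries of exactly two pieces, which blow up to complementary half-spaces. Moreover $\partial^*D\subset\Sigma$, and

$$
\sum_j\operatorname{Per}(P_j)=\operatorname{Per}(D)+2\mathcal H(D^1\cap\Sigma). \tag{2.1}
$$

We call $D^1\cap\Sigma$ the *interface*. If the pieces are partitioned further, the new interface is the union of the old one and the interfaces inside the pieces.

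For an open cube $Q$, the relative isoperimetric inequality gives

$$
|S\cap Q|\le C_d\,\ell(Q)\,\mathcal H(Q\cap\partial^*S)\qquad\text{if }|S\cap Q|\le|Q|/2. \tag{2.2}
$$

We use three results about $GSBD^p$.

- **Traces** [DM, Theorem 5.2]. A function in $GSBD$ has finite one-sided approximate limits at $\mathcal H$-a.e. point of any $C^1$ hypersurface, hence of any countably rectifiable set.
- **Korn's inequality for small jump sets** [CCS, Theorem 1.1]. There is $c=c(d,p)$ such that, for every cube $Q$ and $u\in GSBD^p(Q)$, there are $\omega\subset Q$ and a skew matrix $A$ with
$$
\operatorname{Per}(\omega)\le c\,\mathcal H(J_u),\quad |\omega|\le c\,\mathcal H(J_u)^{\frac d{d-1}},\quad \int_{Q\setminus\omega}|\nabla u-A|^p\le c\int_Q|e(u)|^p. \tag{2.3}
$$
- **Density** [CC, Theorem 1.1]. For $u\in GSBD^p(\Omega)$ there are $u_k\in SBV^p(\Omega;\mathbb R^d)$ with $u_k\to u$ in measure, $e(u_k)\to e(u)$ in $L^p$, and $\mathcal H(J_{u_k}\triangle J_u)\to0$.

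The following piecewise Poincaré inequality is well known; compare [F, Theorem 2.3].

**Lemma 2.1.** *Let $D$ be bounded with finite perimeter, $z\in SBV(\mathbb R^d;\mathbb R^d)$ and $\delta>0$. There is a partition $(P_j)$ of $D$ such that $z$ is within $\delta$ of a constant on each piece, and*
$$\sum_j\operatorname{Per}(P_j)\le\operatorname{Per}(D)+2\mathcal H(J_z\cap D^1)+\frac{C_d}{\delta}\int_D|\nabla z|.$$

*Proof.* Put $s=\delta/\sqrt d$. For each component $z_i$, the coarea formula gives

$$\int_0^s\sum_{k\in\mathbb Z}\mathcal H\big(D^1\cap\partial^*\{z_i>t+ks\}\setminus J_z\big)\,dt=\int_D|\nabla z_i|.$$

It also shows that $\sum_k\operatorname{Per}(\{z_i>t+ks\})<\infty$ for a.e. $t$. Choose such a $t_i$ at which the integrand is at most its mean. Cut $D$ along all the levels $t_i+ks$ of $z_i$, for $i=1,\dots,d$, and use (2.1). ∎

## 3. Logarithmic level sets

In this section $\|\cdot\|$ is the operator norm.

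**Lemma 3.1.** *For every rigid motion $b$, every $\sigma>0$ and every bounded set $S$ of finite perimeter,*
$$\int_S\frac{\|\nabla b\|}{\sigma+|b(x)|}\,dx\le\operatorname{Per}(S).$$

*Proof.* Assume $B=\nabla b\ne0$. By the normal form of skew matrices, there is a two-dimensional invariant subspace, with invariant orthogonal complement, on which $B$ is $\|B\|$ times a rotation. Let $\pi$ be the orthogonal projection onto it. Then $|b(x)|\ge|\pi b(x)|=\|B\|\,|y|$, where $y=\pi x-x_0$ for some $x_0$ in that subspace.

The smooth field $Z_t=y/\sqrt{t^2+|y|^2}$ satisfies $|Z_t|\le1$ and $\operatorname{div}Z_t\ge(t^2+|y|^2)^{-1/2}$. The Gauss–Green formula and the limit $t\to0$ give $\int_S|y|^{-1}dx\le\operatorname{Per}(S)$. ∎

A *$\delta$-partition* for a function $u$ on $D$ is a partition $(P_j)$ of $D$ together with rigid motions $a_j$ such that $|u-a_j|\le\delta$ a.e. on $P_j$.

Until the end of Section 4, fix a bounded open Lipschitz set $D$, a function $u\in GSBD^p(D)$, a number $\delta>0$ and a $\delta$-partition $(P_j,a_j)$. Put $\Sigma=\bigcup_j\partial^*P_j$ and

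$$K=\bigcup_{j\ne k}\{x\in\partial^*P_j\cap\partial^*P_k:\ |a_j(x)-a_k(x)|>2\delta\}.$$

On $\partial^*P_j\cap\partial^*P_k$, the two traces of $u$ are within $\delta$ of $a_j$ and $a_k$ respectively. Hence

$$K\subset J_u. \tag{3.1}$$

For $T\subset D$ of finite perimeter define

$$\mathcal P(T):=\sum_j\operatorname{Per}(P_j\cap T)=\operatorname{Per}(T)+2\mathcal H(T^1\cap\Sigma).$$

The set function $\mathcal P$ is countably subadditive. For $S\subset T$ of finite perimeter, $T^1$ is the disjoint union of $S^1$, $(T\setminus S)^1$ and $T^1\cap\partial^*S$. Together with (2.1), this gives

$$\mathcal P(S)+\mathcal P(T\setminus S)=\mathcal P(T)+2\mathcal H(T^1\cap\partial^*S\setminus\Sigma). \tag{3.2}$$

Since $\partial^*D\subset\Sigma$, every $V\subset\mathbb R^d$ of finite perimeter satisfies

$$\mathcal P(D\cap V)\le\operatorname{Per}(V)+2\mathcal H(V^1\cap\Sigma). \tag{3.3}$$

**Lemma 3.2.** *Let $T\subset D$ have finite perimeter, let $a$ be a rigid motion, and let $\phi\ge0$ be $\lambda$-Lipschitz. Set*

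$$\psi_j=\phi+\log\Big(1+\frac{|a_j-a|}{2\delta}\Big),\qquad S_t=\bigcup_j\big(T\cap P_j\cap\{\psi_j<t\}\big).$$

*There is an integrable function $\tau\ge0$ on $(0,\infty)$ such that, for a.e. $s$, the set $S_s$ has finite perimeter and*
$$\mathcal H(T^1\cap\partial^*S_s\setminus K)\le\tau(s).$$
*Moreover, whenever $S_t\subset V\subset D$ and $V$ has finite perimeter,*

$$\int_0^t\tau(s)\,ds\le\lambda|S_t|+2\mathcal P(V). \tag{3.4}$$

*Proof.* On $\partial^*P_j\cap\partial^*P_k$ write $\psi^-=\min(\psi_j,\psi_k)$ and $\psi^+=\max(\psi_j,\psi_k)$. Outside $K$ we have $\psi^+-\psi^-\le1$. Define

$$\tau(s)=\sum_j\mathcal H(T^1\cap P_j^1\cap\{\psi_j=s\})+\mathcal H\big((T^1\cap\Sigma\setminus K)\cap\{\psi^-\le s\le\psi^+\}\big).$$

The functions $\psi_j$ are continuous. So a point of $T^1\cap P_j^1$ can lie in $\partial^*S_s$ only if $\psi_j=s$ there. Likewise, $\mathcal H$-a.e. point of $T^1\cap\Sigma$ can lie in $\partial^*S_s$ only if $\psi^-\le s\le\psi^+$. This proves the bound by $\tau(s)$.

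By the coarea formula and Lemma 3.1, the integral over $(0,t)$ of the first term of $\tau$ is

$$\sum_j\int_{P_j\cap S_t}|\nabla\psi_j|\le\lambda|S_t|+\sum_j\int_{P_j\cap V}\frac{\|\nabla(a_j-a)\|}{2\delta+|a_j-a|}\le\lambda|S_t|+\mathcal P(V).$$

By Fubini's theorem, the integral of the second term is at most $\sum_j\mathcal H(T^1\cap\partial^*P_j\cap\{\psi_j<t\})$. At each point of the $j$-th set in this sum, $P_j\setminus V$ has density zero, so the point lies in $\partial^*(P_j\cap V)$. The sum is therefore at most $\mathcal P(V)$. This proves (3.4).

Taking $V=T$ shows that $\tau$ is integrable. Finally, $\mathcal H(\partial^*S_s)\le\operatorname{Per}(T)+\mathcal H(K)+\tau(s)$. By Federer's criterion, $S_s$ has finite perimeter for a.e. $s$. ∎

## 4. Moving the interfaces into the jump set

**Proposition 4.1.** *For every $\kappa\in(0,1)$ there is $\Lambda=\Lambda(d,\kappa)\ge1/\kappa$ with the following property. Given a $\delta$-partition $(P_j,a_j)$ as above, put $X=\sum_j\operatorname{Per}(P_j)$. Then there is a $\Lambda\delta$-partition $(P_i',a_i')$ with*

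$$\sum_i\mathcal H(D\cap\partial^*P'_i\setminus J_u)\le\kappa X,\qquad |a_j-a_i'|\le\Lambda\delta\ \text{ on }P_j\cap P_i'.$$

Fix $\eta=\kappa/42$. A *peeling* of a set $T_0\subset D$ of finite perimeter is a finite or infinite sequence of sets of finite perimeter $R_n\subset T_n$, where $T_{n+1}=T_n\setminus R_n$, such that

$$\mathcal H(T_n^1\cap\partial^*R_n\setminus K)\le\eta\,\mathcal P(R_n).$$

**Lemma 4.2.** *Every peeling satisfies $\mathcal P(T_n)\le\mathcal P(T_0)$ and $\sum_n\mathcal P(R_n)\le2\mathcal P(T_0)$. If the $R_n$ exhaust $T_0$, they form a partition whose interface $I$ satisfies $\mathcal H(I\setminus K)\le2\eta\,\mathcal P(T_0)$.*

*Proof.* Since $K\subset\Sigma$ and $\eta\le1/4$, (3.2) gives $\frac12\mathcal P(R_n)\le\mathcal P(T_n)-\mathcal P(T_{n+1})$. Summing proves the first two claims. Almost every point of $I$ lies in $\partial^*R_n\cap\partial^*R_k$ for some $n<k$, and hence in $T_n^1\cap\partial^*R_n$. This gives the last claim. ∎

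In this section dyadic cubes are half-open.

**Lemma 4.3.** *For every $\Theta>0$ there is $L=L(d,\eta,\Theta)$ with the following property. Suppose that $U\subset D$ has finite perimeter and*

$$\mathcal P(U\cap Q)\le\Theta\,\ell(Q)^{d-1}\quad\text{for every dyadic cube }Q. \tag{4.1}$$

*Then $U$ is exhausted by a peeling $(R_n)$ for which there are rigid motions $b_n$ with $|a_j-b_n|\le2e^L\delta$ on $P_j\cap R_n$.*

*Proof.* Let $T\subset U$ have finite perimeter and positive measure. We first show how to peel one set from $T$.

Let $r$ be the largest side of a dyadic cube $Q$ such that $|Q\cap T\cap P_{j_0}|\ge|Q|/2$ for some $j_0$. It exists by Lebesgue's density theorem and the boundedness of $T$. Fix such $Q$ and $j_0$. Each $T\cap P_j$ fills less than half of every dyadic cube of side $2r$. Applying (2.2) in these cubes and summing, we obtain

$$|S|\le C_d\,r\,\mathcal P(S)\quad\text{for all }S\subset T\text{ of finite perimeter}. \tag{4.2}$$

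Apply Lemma 3.2 with $a=a_{j_0}$ and $\phi=\operatorname{dist}(\cdot,Q)/r$, and put $y(t)=\int_0^t\tau$. By (3.4) with $V=S_t$, and by (4.2),

$$y(t)\le C_d\,\mathcal P(S_t)\quad\text{for a.e. }t. \tag{4.3}$$

For $t>0$, the set $S_t$ contains $Q\cap T\cap P_{j_0}$. By the isoperimetric inequality,

$$|S_t|\ge r^d/2,\qquad\mathcal P(S_t)\ge c_d\,r^{d-1}. \tag{4.4}$$

For a positive integer $L$, the set $S_L$ lies in the cube $\hat Q$ of side $(2L+1)r$ concentric with $Q$. This cube is a union of $(2L+1)^d$ dyadic cubes of side $r$. So (3.4) with $V=U\cap\hat Q$ and (4.1) give

$$y(L)\le(1+2\Theta)(2L+1)^dr^{d-1}. \tag{4.5}$$

Suppose that $\tau(s)>\eta\,\mathcal P(S_s)$ for a.e. $s\in(0,L)$. Then $y'\ge(\eta/C_d)\,y$ there by (4.3), and $y(1)\ge\eta c_dr^{d-1}$ by (4.4). Hence

$$y(L)\ge\eta c_d\,e^{\eta(L-1)/C_d}\,r^{d-1}.$$

This contradicts (4.5) once $L=L(d,\eta,\Theta)$ is large. Fix such an $L$. Then for some $s\in(0,L)$, the set $R=S_s$ has finite perimeter and satisfies

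$$\mathcal H(T^1\cap\partial^*R\setminus K)\le\eta\,\mathcal P(R),\qquad|R|\ge r^d/2,\qquad|a_j-a_{j_0}|\le2e^L\delta\ \text{ on }P_j\cap R.$$

Iterate this construction from $T_0=U$, stopping if $|T_n|=0$. Suppose it never stops. The $R_n$ are disjoint and $|R_n|\ge r_n^d/2$, so $r_n\to0$. By (4.2) and Lemma 4.2, $|T_n|\le C_dr_n\mathcal P(U)\to0$. ∎

*Proof of Proposition 4.1.* We split $D$ into a part with small $\mathcal P$ and finitely many regions satisfying (4.1). Let $\mu$ be the restriction of $\mathcal H$ to $\Sigma$, so that $\mu(\mathbb R^d)\le X$.

**Step 1: small scales.** The upper $(d-1)$-density of $\Sigma$ is at most $1$ at $\mu$-a.e. point. So there is $\Theta_0=\Theta_0(d)\ge2d$ such that, for $\mu$-a.e. $x$, all sufficiently small dyadic cubes containing $x$ satisfy $\mu(Q)\le\Theta_0\ell(Q)^{d-1}$.

Let $Z$ be the union of the dyadic cubes of side at most $\ell_0$ that violate this bound. These sets decrease to a $\mu$-null set as $\ell_0\downarrow0$. Fix a dyadic length $\ell_0$ with $\mu(Z)\le\eta X$.

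The set $Z$ is a disjoint union of maximal violating cubes $Q_i$, and $\operatorname{Per}(Q_i)\le\mu(Q_i)$. Put $D_0=D\setminus Z$. By (3.3),

$$\mathcal P(D\cap Z)\le\sum_i3\mu(Q_i)\le3\eta X,\qquad\mathcal P(D_0)\le3X. \tag{4.6}$$

Let $Q$ be dyadic with $\ell(Q)\le\ell_0$ and $Q\not\subset Z$. Then $\mu(Q)\le\Theta_0\ell(Q)^{d-1}$, and every $Q_i$ meeting $Q$ lies in $Q$. Thus

$$\mathcal P(D_0\cap Q)\le\operatorname{Per}(Q)+\sum_{Q_i\subset Q}\operatorname{Per}(Q_i)+2\mu(Q)\le4\Theta_0\ell(Q)^{d-1}. \tag{4.7}$$

The final bound is trivial if $Q\subset Z$.

**Step 2: larger scales.** Put $\Theta=4\Theta_0/\eta$ and $\ell_n=2^n\ell_0$. Given $D_{n-1}$, call a dyadic cube $Q$ of side $\ell_n$ *heavy* if $\mathcal P(D_{n-1}\cap Q)>\Theta\ell_n^{d-1}$. In that case call $U=D_{n-1}\cap Q$ a *region*. Remove these finitely many regions one at a time, and call the remainder $D_n$.

Each removal creates an interface of measure at most $2d\ell_n^{d-1}\le\eta\,\mathcal P(U)$, so the regions form a peeling of $D_0$. By Lemma 4.2 every region has $\mathcal P(U)\le6X$. Hence there are no heavy cubes for large $n$. We count the final remainder as one last region.

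By (4.7) and induction,

$$\mathcal P(D_n\cap Q)\le\Theta\ell(Q)^{d-1}\quad\text{for all dyadic }Q\text{ with }\ell(Q)\le\ell_n.$$

So the last region satisfies (4.1). A region $U$ removed at stage $n$ satisfies this bound for cubes of side less than $\ell_n$. Summing over the $2^d$ children of its cube gives $\mathcal P(U)\le2\Theta\ell_n^{d-1}$. A dyadic cube of side at least $\ell_n$ either contains $U$ or misses it. Hence all regions satisfy (4.1) with constant $2\Theta$.

**Step 3: conclusion.** Partition each region by Lemma 4.3. On $D\cap Z$ keep the pieces $P_j\cap Z$ with their motions $a_j$. Outside $K$, the interface of the resulting partition consists of:

- boundaries of the sets $P_j\cap Z$, of measure at most $3\eta X$ by (4.6);
- the interface between regions, of measure at most $2\eta\,\mathcal P(D_0)\le6\eta X$;
- the interfaces inside regions, of measure at most $2\eta\sum_U\mathcal P(U)\le12\eta X$.

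Almost every interface point is counted in exactly two boundaries. By (3.1), the sum in the proposition is therefore at most $42\eta X=\kappa X$. Take $\Lambda=\max(1+2e^L,1/\kappa)$. ∎

We record two consequences. Put $X'=\sum_i\operatorname{Per}(P_i')$. By (2.1),

$$X'\le\operatorname{Per}(D)+2\mathcal H(J_u)+\kappa X. \tag{4.8}$$

Also by (2.1), $\sum_{i,j}\operatorname{Per}(P_j\cap P_i')\le X+X'$. For affine $b$, the Gauss–Green formula gives $|S|\,|\nabla b|\le\|b\|_{L^\infty(S)}\operatorname{Per}(S)$. Writing $w=\sum a_j\chi_{P_j}$ and $w'=\sum a_i'\chi_{P_i'}$, we get

$$\sum_{i,j}|P_j\cap P_i'|\,|\nabla a_j-\nabla a_i'|\le\Lambda\delta(X+X'),\qquad|D(w-w')|(\mathbb R^d)\le2\Lambda\delta(X+X'). \tag{4.9}$$

## 5. Proof of the piecewise Korn inequality

In this section cubes are open. For $u\in SBV^p(Q;\mathbb R^d)$ put

$$M(Q)=\mathcal H(J_u\cap Q)+\ell(Q)^{d-1}.$$

To a $\delta$-partition we associate the two quantities

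$$X=\sum_j\operatorname{Per}(P_j),\qquad Y=\frac1\delta\sum_j\int_{P_j}|\nabla u-\nabla a_j|.$$

**Lemma 5.1.** *There is $C_1=C_1(d,p)\ge1$ with the following property. Let $Q$ have side $\ell$, let $u\in SBV^p(Q;\mathbb R^d)$, let $\delta>0$, and let $N\ge3$ be an integer. Then there are at most countably many disjoint cubes $Q_i\subset Q$ with*
$$\ell(Q_i)\le\ell/N,\qquad\sum_iM(Q_i)\le C_1M(Q),$$
*and a $\delta$-partition of $W=Q\setminus\bigcup_iQ_i$ with*
$$X+Y\le C_1M(Q)+C_1N^p\,\frac{\ell^{p-1}}{\delta^p}\int_Q|e(u)|^p.$$

*Proof.* Replacing $u$ by $u(\ell\,\cdot)$, we may assume $\ell=1$. Constants below depend only on $d$ and $p$. Write $e_0=\|e(u)\|_{L^p(Q)}$.

Divide $Q$ into $N^d$ tiles of side $s=1/N$. For each tile $q$, choose a cube $\hat q\subset Q$ made of $3^d$ tiles that contains $q$ and all its neighbours. The cubes $\hat q$ have bounded overlap. Let $\omega_q$ and $A_q$ be given by (2.3) on $\hat q$. Call $q$ *good* if $\mathcal H(J_u\cap\hat q)\le c_0s^{d-1}$, where $c_0(d,p)>0$ is so small that this forces $|\omega_q|\le2^{-d-1}|q|$.

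Bisect each good tile $q$ repeatedly, and select the maximal subcubes in which $\omega_q$ has volume fraction greater than $2^{-d-1}$. They cover almost all of $\omega_q\cap q$, and the volume fraction in each is at most $1/2$. By (2.2), each selected cube $q'$ satisfies $\ell(q')^{d-1}\le C\mathcal H(q'\cap\partial^*\omega_q)$.

Let $(Q_i)$ consist of the selected cubes and the tiles that are not good. Then $\sum_i\ell(Q_i)^{d-1}\le C\mathcal H(J_u)$. Hence $\sum_iM(Q_i)\le CM(Q)$ and $\operatorname{Per}(W)\le CM(Q)$.

Put $e_q=(s^{-d}\int_{\hat q}|e(u)|^p)^{1/p}$. Hölder's inequality gives $\sum_qs^de_q\le Ce_0$. For good $q$, (2.3) gives

$$\int_{q\cap W}|\nabla u-A_q|\le Cs^de_q.$$

If two good tiles $q,\tilde q$ share a face, then $q\subset\hat q\cap\hat{\tilde q}$ and $|q\setminus(\omega_q\cup\omega_{\tilde q})|\ge s^d/2$. Hence $|A_q-A_{\tilde q}|\le C(e_q+e_{\tilde q})$. Summing over all such pairs,

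$$\sum s^{d-1}|A_q-A_{\tilde q}|\le CNe_0. \tag{5.1}$$

For $t\in[0,\delta)$, replace each entry $z$ of $A_q$ above the diagonal by $\delta\lfloor(z+t)/\delta\rfloor$. This defines a skew matrix within $C\delta$ of $A_q$. Two numbers $z,z'$ are rounded differently for a set of $t$ of measure at most $|z-z'|$. By (5.1), we can choose $t$ so that the faces between good tiles with different rounded matrices have total area at most $CNe_0/\delta$.

Grouping the good tiles by their rounded matrix gives a finite partition $(W_k)$ of $W$ and skew matrices $B_k$ with

$$\sum_k\operatorname{Per}(W_k)\le CM(Q)+CNe_0/\delta,\qquad\sum_k\int_{W_k}|\nabla u-B_k|\le C(e_0+\delta).$$

Apply Lemma 2.1 on each $W_k$ to $z(x)=(u(x)-B_kx)\chi_Q(x)$. Since $M(Q)\ge1$, this yields a $\delta$-partition of $W$ with $X+Y\le C(M(Q)+Ne_0/\delta)$. Conclude with $Ne_0/\delta\le1+(Ne_0/\delta)^p$. ∎

The constant $C_1$ does not depend on $N$, so we can choose parameters in the following order:

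$$\kappa=\frac1{12C_1},\qquad\Lambda=\Lambda(d,\kappa),\qquad N\ge3\ \text{ with }\ \Lambda^pN^{1-p}\le\frac12,\qquad C_*=\Lambda^pN^p.$$

The choice of $N$ uses $p>1$. Let $\Phi(Q,\delta)$ be the infimum of $X+\kappa Y$ over all $\delta$-partitions for $u$ on $Q$.

**Proposition 5.2.** *For every cube $Q$ of side $\ell$, every $u\in SBV^p(Q;\mathbb R^d)$ and every $\delta>0$,*
$$\Phi(Q,\delta)\le8d\,M(Q)+C_*\frac{\ell^{p-1}}{\delta^p}\int_Q|e(u)|^p.$$

*Proof.* Apply Proposition 4.1 to a $\delta$-partition of $Q$. By (4.8) and (4.9), the resulting $\Lambda\delta$-partition satisfies

$$X'\le2dM(Q)+\kappa X,\qquad Y'\le Y/\Lambda+X+X'.$$

Since $1/\Lambda\le\kappa$, it follows that $X'+\kappa Y'\le4dM(Q)+3\kappa(X+\kappa Y)$. Replacing $\delta$ by $\delta/\Lambda$, we obtain

$$\Phi(Q,\delta)\le4dM(Q)+3\kappa\,\Phi(Q,\delta/\Lambda). \tag{5.2}$$

We claim that there is $C'=C'(d,p)$ such that, for all $n\ge0$ and all $Q,u,\delta$,

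$$\Phi(Q,\delta)\le8dM(Q)+\frac{\ell^{p-1}}{\delta^p}\int_Q\big(C_*|e(u)|^p+2^{-n}C'|\nabla u|^p\big). \tag{5.3}$$

Lemma 2.1, applied to $u\chi_Q$, gives $\Phi(Q,\delta)\le2dM(Q)+C\delta^{-1}\int_Q|\nabla u|$. Since $Ct/\delta\le\ell^{-1}+\ell^{p-1}(Ct/\delta)^p$ for $t\ge0$, this proves the case $n=0$.

Assume (5.3) for $n$. Apply Lemma 5.1 with tolerance $\delta/\Lambda$, and use (5.3) with the same tolerance on each $Q_i$. Joining the partitions gives

$$
\begin{aligned}
\Phi(Q,\delta/\Lambda)\le{}&(1+8d)C_1M(Q)+C_1C_*\frac{\ell^{p-1}}{\delta^p}\int_Q|e(u)|^p\\
&+\Lambda^pN^{1-p}\frac{\ell^{p-1}}{\delta^p}\int_Q\big(C_*|e(u)|^p+2^{-n}C'|\nabla u|^p\big).
\end{aligned}
$$

Insert this in (5.2), using $3\kappa C_1=1/4$ and $3\kappa\Lambda^pN^{1-p}\le1/2$. The coefficient of $M(Q)$ is $6d+\frac14\le8d$. Inside the integral, the coefficient of $|e(u)|^p$ is at most $\frac34C_*$, and that of $|\nabla u|^p$ is at most $2^{-n-1}C'$.

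This proves (5.3). Since $\nabla u\in L^p$, we can let $n\to\infty$. ∎

*Proof of Theorem C.* We first find, for $\delta=\|e(u)\|_{L^p}/M$, a $\delta$-partition of $\Omega$ such that

$$\sum_j\operatorname{Per}(P_j)\le C_2M,\qquad|Dv|(\Omega)\le C_2\delta M, \tag{5.4}$$

where $v=u-\sum a_j\chi_{P_j}$ and $C_2=C_2(\Omega,p)\ge1$.

Suppose first that $u\in SBV^p$, and take any $\delta>\|e(u)\|_{L^p}/M$. Extend $u$ by zero to a fixed cube containing $\Omega$. The extension has a jump set of measure at most $M$. Divide the cube into $n^d$ equal cubes, where $n=\lceil M\rceil\le C(\Omega)M$. Apply Proposition 5.2 in each of them and intersect the pieces with $\Omega$. This gives

$$X+Y\le C\big(M+n+n^{1-p}M^p\big)\le CM.$$

The bounded function $(u-a_j)\chi_{P_j}$ has total variation at most
$$\int_{P_j}|\nabla u-\nabla a_j|+2\delta\,\mathcal H(J_u\cap P_j^1)+\delta\operatorname{Per}(P_j).$$
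Summing over $j$ proves (5.4) in this case.

For general $u$, take $u_k$ from the density theorem, with corresponding numbers $M_k\to M$. Apply the previous case with $\delta_k=\|e(u_k)\|_{L^p}/M_k+1/k$, obtaining $(P_j^k,a_j^k)$. Order the pieces by decreasing volume. By [AFP, Theorem 4.19], along a subsequence $P_j^k\to P_j$ in measure for every $j$, where $(P_j)$ is a partition of $\Omega$.

If $|P_j|>0$, then for large $k$ the affine maps $a_j^k$ are uniformly bounded on subsets of $\Omega$ of measure at least $|P_j|/2$. Hence their coefficients are bounded. Along a diagonal subsequence they converge to rigid motions $a_j$. Then $v_k\to v$ in measure with $|v_k|\le\delta_k$, and lower semicontinuity gives (5.4) with $\delta=\|e(u)\|_{L^p}/M$.

If $\delta>0$, apply Proposition 4.1 with $\kappa=\theta/C_2$, and use (4.8) and (4.9) for the total variation.

If $\delta=0$, unite the pieces that carry the same motion. Two different rigid motions agree at most on an affine subspace of codimension two. So the remaining interface lies in $J_u$. ∎

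## 6. Identification of the Γ-limit

### 6.1 Separation and pasting

**Lemma 6.1.** *Let $B$ be a bounded open Lipschitz set, $L>0$ and $\zeta\ne0$. There are $\rho_0,C>0$ with the following property. Let $\rho<\rho_0$ and $D=x+\rho B$, and let $u\in GSBD^p(D)$ satisfy*
$$\int_D|e(u)|^p+\mathcal H(J_u)\le L\rho^{d-1}.$$
*Then there is a set $S\subset D$ of finite perimeter with*

$$\{|u-\zeta|\le\rho\}\subset S\subset\{|u-\zeta|\le|\zeta|/2\},\qquad\mathcal H(D\cap\partial^*S\setminus J_u)\le\frac{C\rho^{d-1}}{|\log\rho|}.$$

*Proof.* The function $\tilde u=u(x+\rho\,\cdot)$ satisfies $\int_B|e(\tilde u)|^p\le L\rho^{p-1}$ and $\mathcal H(J_{\tilde u})\le L$. Apply Theorem C on $B$ and scale back. We obtain a $\delta$-partition for $u$ with $\mathcal P(D)\le C\rho^{d-1}$, where $\delta=C\rho^{1-1/p}\ge\rho$.

Apply Lemma 3.2 with $T=V=D$, $\phi=0$ and $a\equiv\zeta$. Then $\int_0^\infty\tau\le C\rho^{d-1}$. Put $s_0=\log(|\zeta|/(4\delta))$. For small $\rho$ we have $s_0-1\ge c|\log\rho|$. So there is $s\in(1,s_0)$ for which $S=S_s$ has finite perimeter and

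$$\mathcal H(D\cap\partial^*S\setminus K)\le C\rho^{d-1}/|\log\rho|.$$

By (3.1) this is the required bound.

If $|u-\zeta|\le\delta$ at a point of $P_j$, then $\psi_j\le\log2<s$ there. This gives the first inclusion. On $S$ we have $|u-\zeta|\le\delta+2\delta(e^{s_0}-1)\le|\zeta|/2$, which is the second. ∎

From now on fix $x\in\Omega$, $\nu$ and $\zeta\ne0$, and let $\rho$ be small. The symbol $o(1)$ refers to $\varepsilon\to0$ at fixed $\rho$. The covering argument in the next lemma is taken from [ADF, Section 5.1].

**Lemma 6.2.** *Let $0<\sigma<\rho$.*

*(i) If $S_\varepsilon$ has finite perimeter and $S_\varepsilon\to H^-$ in measure on $B_\rho\setminus B_\sigma$, then*
$$m_\varepsilon^{\rm set}(B_\rho)\le G_\varepsilon(S_\varepsilon,B_\rho)+o(1).$$
*The same holds with the cubes $Q_\rho^\nu(x)$ in place of balls.*

*(ii) If $(S_\varepsilon^+,S_\varepsilon^-,E_\varepsilon)$ are triples with contact sets $\Gamma_\varepsilon$, and $S^\pm_\varepsilon\to H^\pm$ in measure on $B_\rho\setminus B_\sigma$, then*
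$$m_\varepsilon^{\rm jump}(B_\rho)\le G_\varepsilon(E_\varepsilon,B_\rho)+C_d\beta\,\mathcal H(\Gamma_\varepsilon)+o(1).$$

*Proof.* The hypotheses persist when $\sigma$ increases. So it suffices to prove the estimates with an extra error $C\beta(\rho^{d-1}-\sigma^{d-1})$, and then let $\sigma\uparrow\rho$.

For (ii), use Fubini's theorem to choose $s=s_\varepsilon\in(\sigma,\rho)$ such that the inner traces of $S_\varepsilon^\pm$ on $\partial B_s$ differ from $H_\varepsilon^\pm$ on a set of area $o(1)$. Replace $S_\varepsilon^\pm$ by $H_\varepsilon^\pm$ outside $B_s$. The new triple $(\tilde S^+,\tilde S^-,\tilde E)$ has contact set $\tilde\Gamma\subset\overline{B_s}$, and

$$\mathcal H(\tilde\Gamma)\le\mathcal H(\Gamma_\varepsilon)+o(1),\qquad G_\varepsilon(\tilde E,B_\rho)\le G_\varepsilon(E_\varepsilon,B_\rho)+2\beta\gamma(\rho^{d-1}-\sigma^{d-1})+o(1).$$

By the definition of Hausdorff measure, $\tilde\Gamma$ is covered by countably many small open balls whose union $V$ satisfies $V\Subset B_\rho$ and $\operatorname{Per}(V)\le C_d\mathcal H(\tilde\Gamma)+\varepsilon$. Consider the triple

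$$(\tilde S^+\setminus V,\ \tilde S^-\setminus V,\ \tilde E\cup V).$$

At $\mathcal H$-a.e. point of its contact set, both sets $\tilde S^\pm\setminus V$ have density $1/2$. Such a point lies in $\tilde\Gamma$, hence in the open set $V$, which is impossible. So this triple is admissible for $m_\varepsilon^{\rm jump}(B_\rho)$. Its energy is at most $G_\varepsilon(\tilde E,B_\rho)+\beta\operatorname{Per}(V)$.

For (i), choose $s$ in the same way and replace $S_\varepsilon$ by $H^-$ outside $B_s$, or outside $Q_s^\nu(x)$. No covering is needed. ∎

### 6.2 Proof of Theorem A

Write $\rho'=\rho+\rho^2$. Then $\rho'/\rho\to1$ and $(\rho')^{d-1}-\rho^{d-1}=O(\rho^d)$.

**The inequality $h''\le h_0$.** Test the Γ-liminf inequality with the displacements $\zeta\chi_{H_\varepsilon^+}$ and the voids $\Omega\setminus(H_\varepsilon^+\cup H_\varepsilon^-)$. This shows that

$$m_0(\zeta\chi_{H^+},\emptyset,B_\rho)\le2\beta\gamma\rho^{d-1}.$$

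Choose a competitor $(v,F)$ for this infimum that is optimal up to $\rho^d$. It equals $(\zeta\chi_{H^+},\emptyset)$ on some annulus $B_\rho\setminus B_\sigma$. Let $(u_\varepsilon,E_\varepsilon)$ be a recovery sequence for $(v,F)$ in $B_\rho$. By (1.1), for small $\varepsilon$,

$$\int_{B_\rho}|e(u_\varepsilon)|^p+\mathcal H(J_{u_\varepsilon}\cap B_\rho)\le L\rho^{d-1},\qquad L=\frac{2\beta\gamma+2}{\alpha}.$$

Let $S_\varepsilon^+$ be the set given by Lemma 6.1. It is disjoint from $E_\varepsilon$, because $u_\varepsilon=0$ there. Put $S_\varepsilon^-=B_\rho\setminus(S_\varepsilon^+\cup E_\varepsilon)$. The two inclusions in Lemma 6.1 imply that $S_\varepsilon^\pm\to H^\pm$ in measure on the annulus.

At $\mathcal H$-a.e. point of the contact set, $E_\varepsilon$ has density zero. Since $J_{u_\varepsilon}\subset\partial^*E_\varepsilon$, the contact set lies in $\partial^*S_\varepsilon^+\setminus J_{u_\varepsilon}$. Lemmas 6.1 and 6.2(ii) now give

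$$\limsup_{\varepsilon\to0}m_\varepsilon^{\rm jump}(B_\rho)\le m_0(\zeta\chi_{H^+},\emptyset,B_\rho)+\rho^d+\frac{C\rho^{d-1}}{|\log\rho|},$$

with $C$ independent of $\rho$. Divide by $\gamma\rho^{d-1}$ and let $\rho\to0$.

**The inequality $h_0\le h'$.** We follow [ADF]. Take triples that are optimal up to $\varepsilon$ for $m_\varepsilon^{\rm jump}(B_\rho)$, and extend them by $S^\pm_\varepsilon=H_\varepsilon^\pm$ outside $B_\rho$. Their contact sets are null, so $\partial^*E_\varepsilon$ is the disjoint union of $\partial^*S_\varepsilon^+$ and $\partial^*S_\varepsilon^-$. Hence

$$\mathcal E_\varepsilon(\zeta\chi_{S_\varepsilon^+},E_\varepsilon,B_{\rho'})=G_\varepsilon(S_\varepsilon^+,B_{\rho'})+G_\varepsilon(S_\varepsilon^-,B_{\rho'})\le m_\varepsilon^{\rm jump}(B_\rho)+C\rho^d+o(1). \tag{6.1}$$

Pass to a subsequence realizing $\liminf_\varepsilon m_\varepsilon^{\rm jump}(B_\rho)$. The perimeters are locally bounded, so along a further subsequence the pairs converge in measure. The limit lies in $\mathcal G^p(B_{\rho'})$ and equals $(\zeta\chi_{H^+},\emptyset)$ outside $B_\rho$. The Γ-liminf inequality gives

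$$m_0(\zeta\chi_{H^+},\emptyset,B_{\rho'})\le\liminf_{\varepsilon\to0}m_\varepsilon^{\rm jump}(B_\rho)+C\rho^d.$$

Thus $h_0\le h'\le h''\le h_0$.

**The density $g_0$.** Apply Lemma 6.2(i) to the voids of a recovery sequence for any competitor in $m_0(0,H^-,B_\rho)$. This gives $\limsup_\varepsilon m_\varepsilon^{\rm set}(B_\rho)\le m_0(0,H^-,B_\rho)$, and so $g''\le g_0$.

Conversely, let $S_\varepsilon$ be optimal up to $\varepsilon$ for $m_\varepsilon^{\rm set}(B_\rho)$, extended by $H^-$. The preceding compactness argument, applied to $(0,S_\varepsilon)$, gives $g_0\le g'$. This completes (a).

**Part (b).** In (6.1), both $S_\varepsilon^-$ and the complement of $S_\varepsilon^+$ converge to $H^-$ on $B_{\rho'}\setminus B_\rho$. Lemma 6.2(i) gives
$$2m_\varepsilon^{\rm set}(B_{\rho'})\le m_\varepsilon^{\rm jump}(B_\rho)+C\rho^d+o(1).$$
Hence $2\hat g\le\hat h$.

For the upper bounds, let $S_\varepsilon$ be the almost optimal sets just used. Let $S_\varepsilon'$ be either $H^-+z$ or $S_\varepsilon+z$, where $|z|<\varepsilon$. Essential boundaries are Lebesgue null. By Fubini's theorem, for a.e. $z$,

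$$\mathcal H(\partial^*S_\varepsilon\cap\partial^*S'_\varepsilon)=0.$$

Choose such a $z$, and consider in $B_{\rho'}$ the triple

$$S^-=S_\varepsilon\cap S_\varepsilon',\qquad S^+=\mathbb R^d\setminus(S_\varepsilon\cup S_\varepsilon'),\qquad E=S_\varepsilon\triangle S_\varepsilon'.$$

Wherever both $S^\pm$ have density $1/2$, so do $S_\varepsilon$ and $S_\varepsilon'$. The contact set is therefore null. Also $S^\pm\to H^\pm$ on $B_{\rho'}\setminus B_\rho$, and $\partial^*E\subset\partial^*S_\varepsilon\cup\partial^*S_\varepsilon'$. By Lemma 6.2(ii),

$$m_\varepsilon^{\rm jump}(B_{\rho'})\le G_\varepsilon(S_\varepsilon,B_{\rho'})+G_\varepsilon(S'_\varepsilon,B_{\rho'})+o(1). \tag{6.2}$$

The first term on the right is at most $m_\varepsilon^{\rm set}(B_\rho)+C\rho^d+\varepsilon$. With $S_\varepsilon'=H^-+z$, the second is at most $\beta\gamma(\rho')^{d-1}$. Hence $\hat h\le\hat g+\beta$.

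**Part (c).** Suppose $g_\varepsilon$ is upper semicontinuous in the space variable. For fixed $\varepsilon$, the reverse Fatou lemma gives

$$\limsup_{z\to0}G_\varepsilon(S_\varepsilon+z,B_{\rho'})\le G_\varepsilon(S_\varepsilon,B_{\rho'}).$$

Use $S_\varepsilon'=S_\varepsilon+z$ in (6.2), with $z=z_\varepsilon$ sufficiently small. This gives $\hat h\le2\hat g$.

Suppose instead that $\hat g(\cdot,\nu)$ is upper semicontinuous at $x$. Taking complements shows that $\hat g$ is even in $\nu$. As $t\downarrow0$, the pairs $(\zeta\chi_{H_t^+},\,\Omega\setminus(H_t^+\cup H_t^-))$ converge to $(\zeta\chi_{H^+},\emptyset)$. For these pairs the last term of (1.2) vanishes, and the bulk term equals $\mathcal E_0(0,\emptyset,B_\rho)=0$. By (a) and the lower semicontinuity of $\mathcal E_0$,

$$m_0(\zeta\chi_{H^+},\emptyset,B_\rho)\le\mathcal E_0(\zeta\chi_{H^+},\emptyset,B_\rho)\le2\gamma\rho^{d-1}\sup_{y\in B_\rho}\hat g(y,\nu).$$

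Letting $\rho\to0$ gives $\hat h(x,\nu)\le2\hat g(x,\nu)$. In both cases, (b) gives equality. ∎

**Remark 6.3 (sharpness of (b)).** Let $\alpha\le s\le t\le\beta$ and $\Pi=\partial H^-$. Let $g_\varepsilon$ equal $s$ on $\Pi$, $t$ on $\Pi+\varepsilon\nu$, and $\beta$ elsewhere. Clearly $\hat g(x,\nu)=s$. Using the slab between the two hyperplanes as the void in Lemma 6.2(ii) gives $\hat h(x,\nu)\le s+t$.

Conversely, take any admissible triple. Almost every line parallel to $\nu$ within distance $\sqrt{\rho^2-\varepsilon^2}$ of $x$ meets $\partial^*S^+$ and $\partial^*S^-$ at two distinct points of $B_\rho$. The values of $g_\varepsilon$ at these points sum to at least $s+t$. Hence $\hat h(x,\nu)=s+t$. This extends the example in [ADF, Remark 2.5].

### 6.3 Proof of Corollary B

Fix $x$ and $\nu$, and let $\Pi=\partial H^-$. By rescaling, $m_\varepsilon^{\rm set}(Q_r^\nu(y))\to g_{\rm hom}(\nu)r^{d-1}$ for all $y\in\Pi$ and $r>0$. For disjoint open sets $A_1,\dots,A_n\Subset A$, joining competitors gives

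$$m_\varepsilon^{\rm set}(A)\le\sum_im_\varepsilon^{\rm set}(A_i)+\beta\,\mathcal H\Big(\Pi\cap A\setminus\bigcup_iA_i\Big).$$

First take $A=B_\rho$, and let the $A_i$ be small cubes centred on $\Pi$ that nearly cover $\Pi\cap B_\rho$. Next take for $A$ a large cube containing $\overline{B_\rho}$. Let $A_1=B_\rho$, and let the other $A_i$ be small cubes that nearly cover $\Pi\cap A\setminus\overline{B_\rho}$. The two resulting inequalities show that

$$m_\varepsilon^{\rm set}(B_\rho)\to g_{\rm hom}(\nu)\gamma\rho^{d-1}.$$

The same packing argument, with remainder $\beta(1+|\xi|^p)\,|A\setminus\bigcup_iA_i|$, gives $m_\varepsilon^{\rm bulk}(\xi,B_\rho)\to f_{\rm hom}(\xi)|B_\rho|$.

Every subsequence has a further subsequence satisfying (Γ). Along it, $\hat f=f_{\rm hom}$ and $\hat g=g_{\rm hom}$. Since $\hat g$ does not depend on $x$, Theorem A gives $g_0=g_{\rm hom}$ and $h_0=h'=h''=2g_{\rm hom}$. By [ADF, Theorem 2.4(i)], the bulk density is $f_{\rm hom}$. The limit does not depend on the subsequence, so the whole sequence Γ-converges. ∎

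## 7. Griffith energies

The same tools remove the restriction $d=2$, $p\ge2$ from [FPS, Theorem 2.4(ii)]. On $GSBD^p(\Omega)$ consider

$$\mathcal F_\varepsilon(u,A)=\int_Af_\varepsilon(y,e(u))\,dy+\int_{A\cap J_u}g_\varepsilon(y,\nu_u)\,d\mathcal H.$$

Assume that $f_\varepsilon$ is Carathéodory and that (1.1) holds, except that $f_\varepsilon(x,0)=0$ is not required. Write $Q_\rho=Q_\rho^\nu(x)$.

By [FPS, Theorem 2.1 and Remark 2.2], along a subsequence $\mathcal F_\varepsilon(\cdot,A)$ Γ-converges in measure, for every open $A$, to an integral functional $\mathcal F(\cdot,A)$. Its surface density is

$$g_\infty(x,\zeta,\nu)=\limsup_{\rho\to0}\frac{m_{\mathcal F}(\rho)}{\rho^{d-1}},\qquad m_{\mathcal F}(\rho)=\inf\{\mathcal F(v,Q_\rho):v=\zeta\chi_{H^+}\text{ near }\partial Q_\rho\}.$$

**Theorem D.** *Let $d\ge2$ and $1<p<\infty$. Along this subsequence, for every $x\in\Omega$, every unit vector $\nu$ and every $\zeta\ne0$,*

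$$g_\infty(x,\zeta,\nu)=\limsup_{\rho\to0}\liminf_{\varepsilon\to0}\frac{m_\varepsilon^{\rm set}(Q_\rho)}{\rho^{d-1}}=\limsup_{\rho\to0}\limsup_{\varepsilon\to0}\frac{m_\varepsilon^{\rm set}(Q_\rho)}{\rho^{d-1}}.$$

*Proof.* Testing with $\zeta\chi_{H^+}$ gives $m_{\mathcal F}(\rho)\le\beta(\rho^{d-1}+\rho^d)$. Take a competitor that is optimal up to $\rho^d$, and a recovery sequence $u_\varepsilon$ for it. Lemma 6.1 gives sets $S_\varepsilon$ that converge to $H^+$ near $\partial Q_\rho$ and satisfy

$$G_\varepsilon(S_\varepsilon,Q_\rho)\le\mathcal F_\varepsilon(u_\varepsilon,Q_\rho)+C\rho^{d-1}/|\log\rho|.$$

Lemma 6.2(i), applied to their complements, yields

$$\limsup_{\varepsilon\to0}m_\varepsilon^{\rm set}(Q_\rho)\le m_{\mathcal F}(\rho)+\rho^d+C\rho^{d-1}/|\log\rho|.$$

Conversely, let $S_\varepsilon$ be optimal up to $\varepsilon$ for $m_\varepsilon^{\rm set}(Q_\rho)$, extended by $H^-$. The functions $\zeta(1-\chi_{S_\varepsilon})$ have bulk energy at most $\beta(\rho')^d$ in $Q_{\rho'}$. Compactness of sets of finite perimeter and the Γ-liminf inequality give

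$$m_{\mathcal F}(\rho')\le\liminf_{\varepsilon\to0}m_\varepsilon^{\rm set}(Q_\rho)+C\rho^d.$$

Divide both estimates by $\rho^{d-1}$ and let $\rho\to0$. ∎
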